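\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\tg}{\tilde\gamma}

\begin{document}

\title{A tight bound on the complexity of many faces\\ in an arrangement of segments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $n$ line segments in the plane and $m$ faces of their arrangement, we prove that these faces have $O(m^{2/3}n^{2/3}+n\alpha(n))$ edges in total, where $\alpha$ is the inverse Ackermann function. This matches the known lower bound and closes a gap that has been open since 1992, when Aronov, Edelsbrunner, Guibas and Sharir proved the same bound with an additional term $n\log m$. The proof follows each segment while recording a \emph{history}, and separates the edges that change the history from those that leave it unchanged, an accounting that resembles the analysis of search paths in trapezoidal maps. Edges of the first kind yield distinct homotopy classes of arcs, and edges of the second kind are charged to the ends of the segments. The bound holds for arbitrary pseudo-segments. For curves that cross pairwise at most $s$ times we obtain a polynomial improvement of the bound $O(\sqrt m\,\lambda_{s+2}(n))$.
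\end{abstract}

\section{Introduction}
\label{sec:intro}

The many-faces problem for a set $S$ of $n$ curves in the plane is the following: given $m$ distinct faces of the arrangement $\calA(S)$, bound the total number of edges on their boundaries. The case $m=1$ underlies the analysis of motion planning with two degrees of freedom. For larger $m$ the problem generalizes the counting of incidences between points and curves, and it determines the output size of algorithms that construct selected faces without building the whole arrangement.

The answer for lines has been known since 1990. In this work we determine it for line segments, whose faces need not be convex or even simply connected.

\subsection{Previous Work}

For lines, Canham~\cite{Canham} proved a bound of $O(n+m^2)$. Clarkson et al.~\cite{CEGSW} combined it with random sampling and obtained $O(m^{2/3}n^{2/3}+n)$, which is tight by a construction of Edelsbrunner and Welzl~\cite{EW}. Dey and Pach~\cite{DP} gave a short proof in the style of Sz\'ekely's crossing-number method~\cite{Szekely}. An optimal algorithm for constructing the faces was found recently by Wang~\cite{Wang26}.

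A single face of $n$ segments has $O(n\alpha(n))$ edges~\cite{PSS,GSS}, and Wiernik and Sharir~\cite{WS} showed that this can be attained. Together with~\cite{EW}, this gives a lower bound of
\begin{equation}
\label{eq:lower}
\Omega\bigl(m^{2/3}n^{2/3}+n\alpha(n)\bigr)
\end{equation}
for $m$ faces in the worst case; see~\cite{EGS,AEGS}. Edelsbrunner, Guibas and Sharir~\cite{EGS} proved an upper bound of $O(m^{2/3-\delta}n^{2/3+2\delta}+n\alpha(n)\log m)$ for every $\delta>0$. Aronov, Edelsbrunner, Guibas and Sharir~\cite{AEGS} improved it to
\[
O\bigl(m^{2/3}n^{2/3}+n\alpha(n)+n\log m\bigr).
\]
The last term dominates for almost all $m$ up to about $\sqrt n\log^{3/2}n$. For $m=\sqrt n$, for instance, the answer was only known to lie between $n\alpha(n)$ and $n\log n$. The same gap is recorded in the account of the problem in~\cite{Wang22}.

Less is known for other curves. For $x$-monotone pseudo-segments, Agarwal, Aronov and Sharir~\cite{AAS} proved $O(m^{2/3}n^{2/3}+n\log^2 n)$, with $n\log n$ in place of $n\log^2n$ if the curves can be extended to pseudo-lines. For arcs that cross pairwise at most $s$ times, the best general bound of which we are aware is $O(\sqrt m\,\lambda_{s+2}(n))$, due to Edelsbrunner et al.~\cite{EGPPSS}; see also~\cite{HarPeled}. Here $\lambda_s(n)$ is the nearly linear maximum length of a Davenport--Schinzel sequence of order $s$ on $n$ symbols. Stronger bounds are known for special families, such as circles and algebraic curves~\cite{CEGSW,AAS,SZ}.

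Our proof has a parallel in a paper on a different subject. Hemmer, Kleinbort and Halperin~\cite{HKH} analyze the search paths in the history DAG of a trapezoidal map by carrying a \emph{history interval} along each path. They call a node \emph{bouncing} if it compares the query with an endpoint and leaves this interval unchanged. Once the bouncing nodes are ignored, the paths correspond to those of a simpler structure whose size is known. The bouncing nodes, each caused by an endpoint, are paid for separately. We use none of their theorems, but our accounting resembles theirs and we adopt their terminology.

Two ingredients are borrowed. The first is a theorem of Przytycki~\cite{Przytycki} on arcs in punctured surfaces, which takes the place of Canham's bound. The second is the use of repeated bisection to turn an extremal bound into a crossing inequality. This method is due to Pach, Spencer and T\'oth~\cite{PST}, and was developed for multigraphs in~\cite{PT,KPTU,FPS}.

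\subsection*{Contribution}

We prove that the lower bound~(\ref{eq:lower}) is tight, for segments and more generally for pseudo-segments, which need not be $x$-monotone.

Section~\ref{sec:prelim} gives the definitions and states the results that we cite. It joins consecutive edges of the chosen faces along each curve by \emph{links}. Section~\ref{sec:bouncing} divides the links into \emph{bouncing links} and \emph{steps}, and shows that there are only $O(n\alpha(n))$ bouncing links, whatever the value of $m$. Section~\ref{sec:injection} shows that the steps, apart from the first and the last on each curve, lie in essentially distinct homotopy classes. Section~\ref{sec:bounds} counts these classes and concludes the proof. It also treats curves with at most $s$ pairwise crossings. For those we show, among other things, that $n^{1/(s+3)}$ faces obey the same bound as a single face. Conclusions and open problems appear in Section~\ref{sec:conclusion}. The proof of a standard separator lemma is deferred to the Appendix.

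\section{Preliminaries}
\label{sec:prelim}

Subsection~\ref{subsec:defs} sets up the notation, and Subsection~\ref{subsec:arcs} collects what we need about arcs on a punctured sphere. Subsection~\ref{subsec:attempts} explains where the logarithmic term of the earlier bounds comes from.

\subsection{Definitions}
\label{subsec:defs}

Let $S$ be a set of $n$ simple arcs in the plane, which we call \emph{curves}. We assume general position: two curves meet only in finitely many proper crossings, interior to both, and no three curves have a common point. For line segments this is the customary assumption and loses nothing, since one can lengthen the segments slightly and perturb them. The curves are \emph{pseudo-segments} if any two cross at most once. We write $X$ for the total number of crossings. Only the topology of $\calA(S)$ matters, so we take all curves and auxiliary paths to be polygonal, and we regard the plane as part of an oriented sphere.

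The crossings cut the curves into \emph{edges}. Each edge has two sides, and the \emph{complexity} of a face is the number of sides that face it. We use the following bound.

\begin{theorem}[Guibas, Sharir and Sifrony~\cite{GSS}]
\label{thm:single}
If any two of $n$ curves cross at most $s$ times, for a constant $s$, then every face of their arrangement has complexity $O(\lambda_{s+2}(n))$.
\end{theorem}

For pseudo-segments the bound is $O(n\alpha(n))$, since $\lambda_3(n)=\Theta(n\alpha(n))$~\cite{HS}.

Fix $m$ distinct faces, called the \emph{marked faces}, and a \emph{marked point} inside each. Let $K$ be their total complexity. By Euler's formula $m\le X+1$. In view of Theorem~\ref{thm:single} we assume that $m\ge3$.

Each curve gives rise to two \emph{directed curves}. A \emph{contact} of a directed curve $\sigma$ is an edge of $\sigma$ whose left side faces a marked face. Thus there are exactly $K$ contacts. We represent each contact by a point in the interior of its edge, using distinct points for distinct contacts.

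The \emph{tether} of a contact is a simple path that leaves its point on the left of $\sigma$ and runs inside the face to the marked point. We choose the tethers to be pairwise disjoint except at the marked points. They can be drawn one at a time, because every part into which the earlier tethers cut a face has the marked point on its boundary. A tether meets the curves only at its own contact.

\begin{definition}
Let $z,z'$ be consecutive contacts of a directed curve $\sigma$. Their \emph{link} is the directed path that runs from a marked point along the tether of $z$ to $z$, then along $\sigma$ to $z'$, and then along the tether of $z'$. If $z$ and $z'$ have the same face, the link is a simple closed curve and is called a \emph{loop}. The open disk on the left of a loop is its \emph{pocket}, and the open disk on its right is its \emph{exterior}.
\end{definition}

It helps to picture $\sigma$ running east, with its tethers leaving to the north. A link then runs south, east and north, turning left at both contacts. This gives the following.

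\begin{observation}
\label{obs:right}
The part of $\sigma$ before $z$ and the part of $\sigma$ after $z'$ both leave the link on its right. If the link is a loop, both parts lie in its exterior.
\end{observation}

\subsection{Arcs on a Punctured Sphere}
\label{subsec:arcs}

Let $\Sigma$ be a sphere with $M\ge3$ points removed, called \emph{punctures}, and put $\mu(\Sigma)=M-2$. This is the absolute value of the Euler characteristic of $\Sigma$. An \emph{arc} is a simple path in $\Sigma$ whose two ends go to punctures, possibly to the same one. Homotopies of arcs keep the ends at their punctures and avoid all punctures otherwise. An arc is \emph{essential} if it cannot be contracted into a puncture.

We use the following standard facts; see, e.g.,~\cite[Chapter~1]{FM}. An arc is inessential if and only if it is a closed curve through a puncture and one of its two sides contains no puncture. The universal cover of $\Sigma$, with a complete hyperbolic metric of finite area, is an open disk. Every lift of a path that goes to a puncture converges to a point of the boundary circle. An arc is essential if and only if the two ends of a lift converge to different points. Two directed essential arcs are homotopic if and only if they have lifts with the same initial point and the same final point on the circle.

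\begin{theorem}[Przytycki~\cite{Przytycki}]
\label{thm:przytycki}
A family of essential arcs on $\Sigma$ that are pairwise non-homotopic, and pairwise intersect at most once, has at most $2\mu(\mu+1)$ members, where $\mu=\mu(\Sigma)$.
\end{theorem}

We regard the marked points as punctures, so that every link is an arc.

\subsection{Previous Attempts at a Tight Bound}
\label{subsec:attempts}

For lines, the links form a multigraph on the marked points, drawn with $O(n^2)$ crossings. Two convex faces have at most four common tangents, so the multiplicities are bounded and the crossing lemma gives the tight bound~\cite{DP}.

For segments this argument fails in two ways. Two faces may share all $n$ segments, as do the inside and the outside of a polygon. Moreover, one segment may appear many times on one face. The earlier proofs~\cite{EGS,AEGS,AAS} restore the behavior of lines by decomposing the problem recursively, until pieces of segments can be treated as lines. The decomposition has logarithmic depth, and every level costs at least a constant per segment. We do not cut the segments. We show instead that both failures can be charged to their ends.

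\section{Bouncing Links vs.\ Steps}
\label{sec:bouncing}

In this section and the next, $S$ is a set of pseudo-segments.

\begin{definition}
A link is \emph{bouncing} if it is a loop whose pocket contains no marked point. Every other link is a \emph{step}. A step is \emph{inner} if it is neither the first nor the last step of its directed curve.

The steps of a directed curve divide its contacts into \emph{visits}, which are the maximal runs of contacts joined by bouncing links. A contact is \emph{terminal} if it belongs to the first or to the last visit of its directed curve.
\end{definition}

All contacts of a visit have the same face. The definition distinguishes the two sides of a loop, and the next observation deals with the other side.

\begin{observation}
\label{obs:exterior}
If the exterior of a loop $\ell$ of $\sigma$ contains no marked point, then all other links of $\sigma$ are bouncing. Consequently, if $\sigma$ has at least two steps, then all its steps are essential arcs.
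\end{observation}

\begin{proof}
Let $p$ be the marked point of $\ell$. By Observation~\ref{obs:right}, the contacts of $\sigma$ other than those of $\ell$ lie in the exterior of $\ell$. Their tethers do not cross $\ell$, so they end at $p$. Hence every other link $\ell'$ of $\sigma$ is a loop that avoids the pocket of $\ell$.

That pocket is connected. Its boundary contains the portion of $\sigma$ used by $\ell$, whose interior lies in the exterior of $\ell'$. So the pocket of $\ell$ lies in the exterior of $\ell'$. The pocket of $\ell'$ therefore lies in the exterior of $\ell$, and contains no marked point.

For the second claim, an inessential step is a loop with an empty side. This side is not its pocket, so it is the only step of $\sigma$.
\end{proof}

\begin{lemma}
\label{lem:trapped}
Every contact that lies in the pocket of a bouncing link is terminal.
\end{lemma}

\begin{proof}
Let $\Pi$ be the pocket of a bouncing link of $\sigma$, with marked point $p$. Let $y\in\Pi$ be a contact of a directed curve $\tau$. Since $\sigma$ avoids $\Pi$, the two underlying curves are different. The curve $\tau$ can cross the boundary of $\Pi$ only on $\sigma$, and hence at most once. So the part of $\tau$ after $y$, or the part before $y$, lies in $\Pi$. The two cases are symmetric, and we assume the former.

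The tethers of $y$ and of all later contacts of $\tau$ stay in $\Pi$ and end at $p$. Thus every link of $\tau$ after $y$ is a loop contained in $\Pi\cup\{p\}$. One side of such a loop lies in $\Pi$ and contains no marked point. If this side is always the pocket, then all these links are bouncing, and $y$ belongs to the last visit of $\tau$. Otherwise $\tau$ has at most one step, by Observation~\ref{obs:exterior}, and all its contacts are terminal.
\end{proof}

\begin{lemma}
\label{lem:charge}
Every bouncing link can be charged to a terminal contact, so that no contact is charged twice. If the link joins the contacts $z,z'$ of $\sigma$, then the charged contact has the same face as $z$, and lies on a curve that crosses $\sigma$ between $z$ and $z'$.
\end{lemma}

\begin{proof}
Let $f$ be the face of $z$. Walk along the boundary of $f$ from $z$, keeping $f$ on the left. Since $z'$ lies on a later edge of $\sigma$, the edge of $z$ ends at a crossing between $z$ and $z'$. There the walk turns left onto an edge of the crossing curve. Let $y$ be the contact formed by the side of this edge that faces $f$.

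The edge of $y$ enters the pocket of the link. Its interior meets neither $\sigma$ nor the tethers of $z$ and $z'$. So $y$ lies in the pocket, and is terminal by Lemma~\ref{lem:trapped}. We charge the link to $y$. Since $z$ is the predecessor of $y$ in the boundary walk, $y$ determines the link.
\end{proof}

\begin{lemma}
\label{lem:terminal}
There are $O(n\alpha(n))$ terminal contacts.
\end{lemma}

\begin{proof}
For a marked face $f$, let $S_f$ be the set of curves that have a terminal contact with $f$, in either direction. Each of the $2n$ directed curves has terminal contacts with at most two faces, so $\sum_f|S_f|\le4n$.

Let $F$ be the face of $\calA(S_f)$ that contains $f$. Every terminal contact with $f$ lies on an edge of $\calA(S_f)$, on a side that faces $F$. Two contacts of the same visit cannot lie on the same edge of $\calA(S_f)$. Indeed, there is a bouncing link between them, and the curve to which Lemma~\ref{lem:charge} charges it belongs to $S_f$ and crosses between them.

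Hence each side facing $F$ carries at most two terminal contacts with $f$, one from the first visit of its directed curve and one from the last. By Theorem~\ref{thm:single} the total is $\sum_fO(|S_f|\,\alpha(n))=O(n\alpha(n))$.
\end{proof}

\begin{proposition}
\label{prop:reduction}
Let $S$ be a set of $n$ pseudo-segments, and let $J$ be the number of inner steps. Then there are at most $J+6n$ visits, and $K\le J+O(n\alpha(n))$.
\end{proposition}

\begin{proof}
A directed curve with $j$ inner steps has at most $j+3$ visits. The number of contacts equals the number of visits plus the number of bouncing links. The latter is $O(n\alpha(n))$ by Lemmas~\ref{lem:charge} and~\ref{lem:terminal}.
\end{proof}

\section{An Injection from Inner Steps to Homotopy Classes}
\label{sec:injection}

Many inner steps may join the same two faces. We show next that they must then pass the other marked points in different ways.

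Let $\Sigma$ be the sphere punctured at the marked points. A directed curve $\sigma$ and its tethers form a tree in $\Sigma$, which lifts homeomorphically to the universal cover. Fix a lift $\ts$. The \emph{history} of a contact is the point of the boundary circle at which its lifted tether ends. It records the face of the contact, and also the route by which the curve reaches that face. A bouncing link is inessential, so it leaves the history unchanged. If $\sigma$ has at least two steps, then every step changes the history, by Observation~\ref{obs:exterior}.

\begin{observation}
\label{obs:return}
Suppose that two contacts $z,z'$ of $\ts$ have the same history $Q$. Then all contacts between them have history $Q$, or all contacts not between them have history $Q$.
\end{observation}

\begin{proof}
The two lifted tethers and the portion of $\ts$ between $z$ and $z'$ form a Jordan curve that meets the circle only at $Q$. It bounds a region whose closure meets the circle only at $Q$. If the region lies on the left of $\ts$, it contains the tethers of the contacts between $z$ and $z'$. If it lies on the right, it contains the rest of $\ts$ and the tethers attached to it. A tether in the region can only end at $Q$.
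\end{proof}

\begin{corollary}
\label{cor:four}
Let an inner step of $\ts$ lead from history $P$ to history $Q$. Then some earlier contact and some later contact of $\ts$ have histories outside $\{P,Q\}$. Moreover, no other step of $\ts$ leads from $P$ to $Q$.
\end{corollary}

\begin{proof}
Let $O,P,Q,R$ be the histories of the four consecutive visits around the step, so that $O\ne P\ne Q\ne R$. If $O=Q$, Observation~\ref{obs:return} gives $P=Q$ or $R=Q$, which is false. In the same way $R\ne P$. A second step from $P$ to $Q$ would give four contacts with histories $P,Q,P,Q$ in this order, which the observation also excludes.
\end{proof}

\begin{proposition}
\label{prop:injection}
Choose one direction for every curve of $S$. Let $\gamma$ and $\gamma'$ be inner steps of the chosen directed curves that have no contact in common. Then $\gamma$ and $\gamma'$ are not homotopic as directed arcs.
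\end{proposition}

\begin{proof}
Let the steps belong to $\sigma$ and $\sigma'$, and suppose that they are homotopic. Choose lifts $\ts$ and $\ts'$ such that the lifted steps $\tg$ and $\tg'$ both lead from $P$ to $Q$. By Corollary~\ref{cor:four}, $\ts\ne\ts'$. If $\sigma=\sigma'$, the two lifts are therefore disjoint. Otherwise they cross at most once, because $\ts$ projects injectively to $\sigma$. We obtain a contradiction by exhibiting two crossings.

The arcs $\tg$ and $\tg'$ can meet in the open disk only at a crossing of $\ts$ and $\ts'$. Follow both from $P$ to their next common point, which is this crossing if they have one, and $Q$ otherwise. The two portions bound a region $E$ whose closure meets the circle in a subset of $\{P,Q\}$. The region lies on the right of one of the two arcs, say $\tg$. Let $z$ and $z'$ be the first and the second contact of $\tg$.

The contact $z$ lies on the boundary of $E$. By Observation~\ref{obs:right}, if we follow $\ts$ backwards from $z$, we enter $E$. By Corollary~\ref{cor:four}, we later reach a contact whose history is neither $P$ nor $Q$. Its tether avoids the boundary of $E$ and ends outside the closure of $E$, so this contact lies outside $E$. Hence we must cross the boundary of $E$. We cannot cross $\ts$ itself or a tether, so $\ts$ crosses $\ts'$ before $z$.

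If $\tg$ and $\tg'$ cross, that crossing lies between $z$ and $z'$, and we have found two crossings. If they do not, then $z'$ also lies on the boundary of $E$. The same argument, following $\ts$ forwards from $z'$, gives a second crossing after $z'$.
\end{proof}

\begin{corollary}
\label{cor:family}
There is a family of at least $J/8$ essential arcs on $\Sigma$ that are pairwise non-homotopic, pairwise cross at most once, and have at most $X$ crossings in total.
\end{corollary}

\begin{proof}
For every curve choose the direction that has more inner steps, and keep every other inner step, starting with the first. At least $J/4$ steps remain, and no two have a contact in common. They are essential by Observation~\ref{obs:exterior}. Apart from the punctures they meet only at crossings of $S$, and each crossing of $S$ lies on at most two of them. By Proposition~\ref{prop:injection}, a homotopy class of undirected arcs contains at most two of these steps. Keep one from each class.
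\end{proof}

Theorem~\ref{thm:przytycki} now gives $J=O(m^2)$, and hence $K=O(n\alpha(n)+m^2)$. This is the analogue of Canham's bound for segments, and it is already tight for $m\le\sqrt n$.

\section{Bounds for Many Faces}
\label{sec:bounds}

Subsection~\ref{subsec:amplify} converts a bound such as $O(m^2)$ into one that depends on the number of crossings. The following two subsections apply it to pseudo-segments and to general curves.

\subsection{From an Extremal Bound to a Crossing Bound}
\label{subsec:amplify}

The usual proof of the crossing lemma deletes vertices at random. We cannot do this, since arcs may become homotopic when punctures are forgotten. We cut the sphere instead, following~\cite{PST,PT,KPTU}.

Fix a constant $c$. A \emph{figure} on a punctured sphere is an arc, or more generally an embedded tree, that has at most $c$ ends, all of which go to punctures. A \emph{system} is a finite family of figures that meet each other only at punctures and at proper crossings, no three at one crossing. The degree $\deg p$ of a puncture $p$ is the number of ends at $p$. The \emph{weight} of a system is its number of crossings plus $\sum_p(\deg p)^2$.

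\begin{lemma}
\label{lem:separator}
For every system of weight $W$ on a sphere with $M\ge5$ punctures, there is a simple closed curve that avoids the punctures, has at most $3M/4$ of them on each side, and meets $O(\sqrt W)$ figures.
\end{lemma}

This is a form of the planar separator theorem, and we include a proof in Appendix~\ref{app:separator}. We consider three operations on systems.
\begin{itemize}
\item \emph{Deleting} a figure.
\item \emph{Splitting} a puncture $p$. The ends at $p$ are divided into groups that are consecutive around $p$. The ends of each group are brought together, without new crossings, and stopped at a new puncture near $p$. The point $p$ remains a puncture.
\item \emph{Restricting} to one side of a simple closed curve that meets no figure and no puncture. That side, an open disk with punctures, is regarded as a punctured sphere in which the boundary of the disk is one more puncture.
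\end{itemize}

\begin{lemma}
\label{lem:amplify}
Let $k>1$, and let $\mathcal P$ be a class of systems that is closed under the three operations. Suppose that every system in $\mathcal P$, on a surface $\Sigma$ with $\mu(\Sigma)\ge1$, has $O(\mu(\Sigma)^k)$ figures. Then a system in $\mathcal P$ with $m\ge3$ punctures and at most $X$ crossings has
\[
O\bigl(m^{k/(2k-1)}X^{(k-1)/(2k-1)}+m\bigr)
\]
figures.
\end{lemma}

\begin{proof}
Let $e$ be the number of figures. We may assume that $e\ge m$. Put $d=\lceil ce/m\rceil$, and split every puncture into as few groups of at most $d$ ends as possible. This creates at most $ce/d+m\le2m$ new punctures. The resulting system has $\mu\le3m$ and weight
\[
W\le X+ced=O(X+e^2/m).
\]

Let $t\ge10$ be a parameter. As long as some system has $\mu>t$, take the curve given by Lemma~\ref{lem:separator}, delete the figures that it meets, and replace the system by its restrictions to the two sides. If the sides contain $M_1$ and $M_2$ punctures, then the new systems have $\mu_j=M_j-1$. Therefore
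\[
\mu_1+\mu_2=\mu
\qquad\text{and}\qquad
\mu_j\le\tfrac34(\mu+2)-1\le\tfrac45\mu .
\]
In particular $\mu_j\ge1$. The two new weights add up to at most the old one.

For $i\ge0$, consider the systems that arise in this process and satisfy $(5/4)^it<\mu\le(5/4)^{i+1}t$. None of them descends from another. So there are at most $3m(4/5)^i/t$ of them, and their weights add up to at most $W$. By the Cauchy--Schwarz inequality, cutting them deletes $O\bigl(\sqrt{Wm(4/5)^i/t}\bigr)$ figures. Summing over $i$, the number of deleted figures is at most
\[
C\sqrt{(mX+e^2)/t}
\]
for a constant $C\ge2$. We choose $t=4C^2(1+mX/e^2)$, so that at least $e/2$ figures survive.

The final systems belong to $\mathcal P$ and satisfy $1\le\mu_j\le t$ and $\sum_j\mu_j\le3m$. Hence
\[
e/2\le\sum_jO(\mu_j^k)=O(m\,t^{k-1}).
\]
If $mX\le e^2$, then $t=O(1)$ and $e=O(m)$. Otherwise $e^{2k-1}=O(m^kX^{k-1})$.
\end{proof}

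\subsection{A Tight Bound for Pseudo-Segments}
\label{subsec:pseudo}

\begin{proposition}
\label{prop:inner}
For a set of pseudo-segments with $X$ crossings, the number of inner steps is $J=O(m^{2/3}X^{1/3}+m)$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the class of systems of essential arcs that are pairwise non-homotopic and pairwise cross at most once. It is clearly closed under deletion. It is closed under restriction, because a homotopy within one side of the curve is also a homotopy in the whole surface.

For splitting, join each new puncture to the old one by a fixed short path. Appending these paths to a new arc recovers the old arc up to homotopy. A homotopy between two new arcs, or a contraction of a new arc, avoids the old punctures. After the paths are appended, it becomes a homotopy or a contraction of the old arcs. So $\mathcal P$ is closed under splitting as well.

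By Theorem~\ref{thm:przytycki}, Lemma~\ref{lem:amplify} applies with $k=2$. We apply it to the family of Corollary~\ref{cor:family}.
\end{proof}

Combining Propositions~\ref{prop:reduction} and~\ref{prop:inner}, and using $m\le X+1$, we obtain the following theorem.

\begin{theorem}
\label{thm:pseudo}
Let $S$ be a set of $n$ pseudo-segments with $X$ crossings. Any $m$ distinct faces of $\calA(S)$ have total complexity $O(m^{2/3}X^{1/3}+n\alpha(n))$.
\end{theorem}

A curve that bounds a marked face has a visit to that face. So the same propositions show that there are only $O(m^{2/3}X^{1/3}+n)$ pairs consisting of a marked face and a curve on its boundary. The factor $\alpha(n)$ is entirely due to repeated appearances of a curve on one face.

\subsection{Curves with More Crossings}
\label{subsec:general}

Now suppose that any two curves of $S$ cross at most $s$ times, for a constant $s\ge1$. A pocket no longer traps the curves that enter it, and we use longer figures in place of steps.

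A \emph{comb} consists of a directed simple path, its \emph{spine}, together with $s+3$ tethers that leave the spine on its left and end at distinct punctures. The first and the last tether are attached at the ends of the spine. In a system of combs we require that crossings occur only between spines.

\begin{lemma}
\label{lem:combs}
If two combs of a system have the same sequence of punctures, then their spines cross at least $s+1$ times.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be the combs and $p_1,\dots,p_{s+3}$ the punctures. Let $a_i$ be the path in $a$ from $p_i$ to $p_{i+1}$, and define $b_i$ likewise. Consecutive paths of a comb share a tether. We push them slightly to opposite sides of this tether, so that they meet only at its puncture. Let $C_i$ be the closed curve formed by $a_i$ and $b_i$.

Fix $2\le i\le s+2$. Both tethers to $p_i$ are attached on the left of their spines. Hence the four ends at $p_i$ appear in the cyclic order $a_{i-1},a_i,b_{i-1},b_i$, up to reversal, and $C_{i-1}$ crosses $C_i$ at $p_i$. Two closed curves on the sphere cross an even number of times. Since $p_{i-1}\ne p_{i+1}$, it follows that $a_{i-1}$ crosses $b_i$, or $b_{i-1}$ crosses $a_i$. This is a crossing of the spines, and different values of $i$ give different crossings.
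\end{proof}

\begin{theorem}
\label{thm:general}
Let $S$ be a set of $n$ curves, any two of which cross at most $s$ times. Any $m$ distinct faces of $\calA(S)$ have total complexity
\[
O\Bigl(\bigl(m^{\frac{s+3}{2s+5}}\,n^{\frac{2s+4}{2s+5}}+n\bigr)\cdot\frac{\lambda_{s+2}(n)}{n}\Bigr).
\]
In particular, the complexity is $O(\lambda_{s+2}(n))$ for $m\le n^{1/(s+3)}$.
\end{theorem}

\begin{proof}
Let $n_f$ be the number of curves on the boundary of a marked face $f$, and put $I=\sum_fn_f$. For every curve, select one contact with each marked face that it bounds. Direct the curve so that at least half of its selected contacts are on its left, and discard the others. Divide the remaining contacts into runs of $s+3$ consecutive ones, leaving at most $s+2$ unused. Each run defines a comb. If $e$ is the number of combs, then $I\le2(s+3)(e+n)$.

The class of systems of combs whose spines cross pairwise at most $s$ times is closed under the three operations. By Lemma~\ref{lem:combs}, such a system has at most $(\mu+2)^{s+3}$ members. We apply Lemma~\ref{lem:amplify} with $k=s+3$. Since $m\le X+1=O(n^2)$, this gives
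\[
I=O\bigl(m^{\frac{s+3}{2s+5}}\,n^{\frac{2s+4}{2s+5}}+n\bigr).
\]

A face $f$ is also a face, with the same complexity, in the arrangement of the $n_f$ curves that bound it. By Theorem~\ref{thm:single} its complexity is $O(\lambda_{s+2}(n_f))$. Concatenating sequences on disjoint alphabets shows that $\lambda_{s+2}(n_f)/n_f\le2\lambda_{s+2}(n)/n$. Summing over $f$ completes the proof.
\end{proof}

Up to a constant factor, this bound is the smaller one by a factor of $\min\{\sqrt m,\,(n^2/m)^{1/(4s+10)}\}$ when compared with $\sqrt m\,\lambda_{s+2}(n)$.

\subsection{Summary}

Line segments in general position are pseudo-segments, and $n$ pseudo-segments have fewer than $n^2$ crossings. Theorem~\ref{thm:pseudo} and the known lower bound~(\ref{eq:lower}) therefore give our main result.

\begin{theorem}
\label{thm:main}
The maximum total complexity of $m$ distinct faces in an arrangement of $n$ line segments, or of $n$ pseudo-segments, is
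\[
\Theta\bigl(m^{2/3}n^{2/3}+n\alpha(n)\bigr).
\]
\end{theorem}

\section{Conclusions and Open Problems}
\label{sec:conclusion}

We have determined the worst-case complexity of many faces in an arrangement of segments. It is the sum of the bound for many faces of lines and the bound for one face of segments, and the proof accounts for the two terms separately. The steps that change the history behave like the edges of a simple graph, and contribute the first term. The bouncing links are charged to the first and last visits of the segments, and contribute the second.

We do not claim that Theorem~\ref{thm:general} is tight, and for $s=1$ it is weaker than Theorem~\ref{thm:pseudo}. The incidence bound of Pach and Sharir~\cite{PS} for points and curves corresponds to $k=s+1$ in Lemma~\ref{lem:amplify}, whereas our combs give $k=s+3$. For $s=1$, Przytycki's theorem removes this difference. Can it be removed for every $s$? That is, do $m$ faces always have complexity $O(m^{(s+1)/(2s+1)}n^{2s/(2s+1)}+\lambda_{s+2}(n))$?

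\appendix

\section{A Separating Curve for a System of Figures}
\label{app:separator}

We prove Lemma~\ref{lem:separator} by the circle-packing method of Miller, Teng, Thurston and Vavasis~\cite{MTTV}. It rests on two facts, both of which can be found there.
\begin{enumerate}
\item[(i)] (Koebe's theorem.) Every simple triangulation of the sphere can be realized by spherical caps with disjoint interiors, one for each vertex, such that the caps of adjacent vertices touch.
\item[(ii)] For any $M\ge5$ points on the sphere there is a M\"obius transformation after which every open hemisphere contains at most $3M/4$ of them.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:separator}]
Form a graph on the sphere whose vertices are the punctures, the crossings and the branch points of the figures, and whose edges are the pieces of the figures between them. Subdivide every edge twice, so that the graph is simple, and add edges to obtain a simple triangulation.

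Let $w_v$ be the number of figures that contain the vertex $v$. For a puncture $w_v\le\deg v$, and for every other vertex $w_v\le2$. The number of other vertices is at most a constant times the number of crossings plus the number of figures. The number of figures is at most $\sum_p\deg p$. Hence $\sum_vw_v^2=O(W)$.

By (i), after a homeomorphism of the sphere, every vertex lies in its own cap and every edge lies in the union of the caps of its endpoints. M\"obius transformations map caps to caps. So by (ii) we may also assume that every open hemisphere contains at most $3M/4$ punctures. Let $r_v$ be the angular radius of the cap of $v$. Comparing areas gives $\sum_vr_v^2=O(1)$.

Choose a great circle uniformly at random. With probability one it contains no puncture, and it meets the cap of $v$ with probability at most $r_v$. If it meets a figure, then it meets the cap of a vertex of that figure. By the Cauchy--Schwarz inequality, the expected number of figures that it meets is at most
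\[
\sum_vw_vr_v\le\Bigl(\sum_vw_v^2\Bigr)^{1/2}\Bigl(\sum_vr_v^2\Bigr)^{1/2}=O(\sqrt W).
\]
Some great circle that avoids the punctures attains this bound. Its preimage on the original sphere is the required curve.
\end{proof}

\end{document}
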